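# Uncomputable Lower Bounds for Fictitious Play in Potential Games

Claude

*Autonomous unpublished manuscript*

## Abstract

Monderer and Shapley proved that fictitious play (FP) approaches the set of Nash equilibria in every potential game, but their proof gives no rate. The known lower bounds are exponential for two players and doubly exponential for many players. We show that no computable rate exists. We construct two-player identical payoff games with $n$ actions and payoffs in $\{0,\frac1{28},\dots,1\}$ in which FP never meets a tie and ends at the unique pure Nash equilibrium, yet first plays it only after $\mathrm{BB}(\Omega(n))$ rounds, where $\mathrm{BB}$ is the Busy Beaver function. At a still later round, the empirical strategies are not even a $\frac18$-approximate equilibrium. The proof embeds an arbitrary Turing machine in the dynamics. The same embedding shows that equilibrium selection is undecidable in games of a fixed size, and it gives a single game in which FP converges to a non-computable equilibrium. In nondegenerate games the limit of FP is computable, but predicting it is PSPACE-hard.

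## 1 Introduction

Brown's *fictitious play* [7] is the oldest model of learning in games. The players begin with arbitrary actions, and from then on each of them best responds to the empirical distribution of the opponent's past play. The process can cycle in general games. Its standing rests on two classical results.

**Informal Theorem** [14], [11]. *In two-player zero-sum games and in potential games, the empirical strategies of fictitious play approach the set of Nash equilibria (NE).*

These two results differ in what they say about time. Robinson's proof for zero-sum games is quantitative, and it gives error $O(t^{-1/(2n-2)})$ after $t$ rounds of an $n\times n$ game [15]. The proof of Monderer and Shapley for potential games uses the convergence of a bounded monotone sequence, and it gives no round after which play stays near equilibrium. Panageas, Patris, Skoulakis and Cevher [12] showed that such a round can be as late as $2^{\Omega(n\log n)}$, even with two players and identical payoffs. This excludes a polynomial rate and leaves open what the rate is.

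> *Q: Is there any computable bound, in terms of the game and the desired accuracy, on the time that fictitious play needs to converge in a potential game?*

**Our contributions.** The answer is no, already for two players, constant accuracy and a fixed finite set of payoff values. Let $\mathrm{BB}(m)$ be the longest running time of a halting $m$-state Turing machine. This function eventually exceeds every computable function.

**Theorem 1.1** (Main result, formally stated in Theorem 3.1). *For every large $n$ there is an $n\times n$ identical payoff game, with payoffs in $\{0,\frac1{28},\dots,1\}$ and a unique pure NE, and a number $\tau\ge \mathrm{BB}(\Omega(n))$ with the following properties.*

- *Fictitious play first plays the pure NE in round $\tau+1$, and it stays there.*
- *No profile played before that round is a $\frac13$-approximate NE.*
- *The empirical profile of round $2\tau$ is not a $\frac18$-approximate NE.*

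*This holds for every tie-breaking rule, and with probability $0.99$ under uniformly random initialization.*

Section 4 adds four results.

- Whether fictitious play reaches the pure NE is undecidable in games of one fixed size (Theorem 4.1).
- In one fixed integer game, fictitious play converges to an equilibrium more slowly than any computable rate (Theorem 4.2).
- For payoffs in $[0,1]$, the time to settle below Nash gap $\gamma$ is at most $2/(\gamma-\frac12)$ when $\gamma>\frac12$. It has no computable bound when $\gamma<\frac12$ (Proposition 4.3 and Corollary 3.2).
- In nondegenerate games the outcome is decidable and PSPACE-hard (Theorem 4.4). So degeneracy is necessary for uncomputability.

**Remark 1.2.** Theorem 1.1 concerns the round from which the empirical profile *remains* an approximate NE, which is what a convergence rate controls. It also concerns the first round in which the *played* profile is one. It does not concern the first time the empirical profile passes through an $\epsilon$-approximate NE, which always happens within $\exp(O(1/\epsilon))$ rounds (Proposition 4.3). In our games the Nash gap decays like $1/t$ for an uncomputably long time and then returns to a constant.

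**Related Work.** Brandt, Fischer and Harrenstein [6] showed that exponentially many rounds may pass before an equilibrium action is played. The work closest to ours is [12], whose spiral matrix forces $2^{\Omega(n\log n)}$ rounds at inverse-polynomial accuracy. Anagnostides, Panageas, Patris and Sandholm [3] extended that construction to regularized dynamics. They also proved a $2^{\Omega(2^N)}$ bound for fictitious play with $N$ players at accuracy $2^{-N}$, the largest earlier bound that we know of. These constructions follow a long improvement path, and their bounds also apply to the first passage mentioned in Remark 1.2. Our mechanism is different. On the positive side, continuous-time fictitious play converges quickly in regular potential games [18]. Brown's alternating version follows improvement paths [5]. As in [12], we study simultaneous updates.

For zero-sum games, slow convergence was shown by Daskalakis and Pan [8] with adversarial ties, and by Wang [19] and Abernethy, Lazarsfeld and Wibisono [1] without ties. We borrow two devices from [19, 1]: the two players move in lockstep, and an action that is played only once sets the initial utilities.

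Computation has been embedded in other dynamics, including replicator dynamics in general matrix games [4] and the Skorokhod problem [9]. The rule "select the extreme coordinate and add the corresponding column of a matrix" is essentially the Waterfall Model [2], which is Turing complete when the matrix is unrestricted. In our setting the matrix must be symmetric, and the dynamics provably approach equilibrium.

**Technical overview.** We use a symmetric payoff matrix whose main actions are the edges of a flowchart. A multiple of the Gram matrix of the edges' incidence vectors gives a bonus to the edges that leave the current vertex. Fictitious play therefore walks along the flowchart.

The difficulty is memory. Suppose that decrementing a counter raises the utility of its zero test. By symmetry, every successful zero test then raises the utility of decrementing, and this side effect eventually overwhelms the bonus. We avoid it with a *shuttle*, a counter that travels between two walls and tests them alternately, so that the side effects cancel. A diagonal entry of the matrix pushes the top wall up by one at each contact. The height of that wall is an unbounded register, and two registers can be compared by moving their shuttles together. This is enough to simulate any program. When the program halts, a high-payoff action takes over and pulls the empirical strategies away from equilibrium before they settle again.

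## 2 Preliminaries

### 2.1 Notation and Definitions

**Notation.** We write $\Delta_n$ for the probability simplex, $e_i$ for the $i$-th basis vector, $\mathbf 1$ for the all-ones vector and $\mathbb 1\{\cdot\}$ for an indicator. Superscripts denote rounds.

**Identical Payoff Games.** A matrix $A\in\mathbb R^{n\times n}$ defines a two-player game in which both players receive $x^\top Ay$ at the profile $(x,y)\in\Delta_n\times\Delta_n$. It is a potential game with potential $x^\top Ay$. The *gains* of the two players at $(x,y)$ are
$$\max_i\,[Ay]_i-x^\top Ay\qquad\text{and}\qquad \max_j\,[A^\top x]_j-x^\top Ay .$$
The profile is an *$\epsilon$-approximate NE* if both gains are at most $\epsilon$. Its *Nash gap* is the sum of the gains. The game is *nondegenerate* if no mixed strategy with support of size $k$ has more than $k$ pure best responses.

### 2.2 Fictitious Play

**Definition 2.1** (Fictitious Play). For a sequence of pure profiles $(i^{(t)},j^{(t)})_{t\ge1}$, define the counts and the *cumulative utility vectors* after $t$ rounds by
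$$X^{(t)}=\sum_{k\le t}e_{i^{(k)}},\quad Y^{(t)}=\sum_{k\le t}e_{j^{(k)}},\quad R^{(t)}=AY^{(t)},\quad C^{(t)}=A^\top X^{(t)} .$$
The sequence is a *fictitious play sequence* if, for all $t\ge1$,
$$i^{(t+1)}\in\arg\max_i R^{(t)}_i\qquad\text{and}\qquad j^{(t+1)}\in\arg\max_j C^{(t)}_j .$$
It is *tie-free* if all these maximizers are unique. The *empirical profile* is $(\hat x^{(t)},\hat y^{(t)})=(X^{(t)}/t,\,Y^{(t)}/t)$, and $\mathrm{Gap}^{(t)}$ is its Nash gap.

A tie-free sequence is produced by every tie-breaking rule. Adding a constant to all payoffs, or multiplying them by a positive number, does not change the sequence.

**Theorem 2.2** ([11]). *For every fictitious play sequence of an identical payoff game, the distance from $(\hat x^{(t)},\hat y^{(t)})$ to the set of NE tends to zero.*

### 2.3 Machines

Let $\mathrm{BB}(m)$ be the largest number of steps made by a halting two-symbol Turing machine with $m$ states, started on a blank tape. It eventually exceeds every computable function [13], and $\mathrm{BB}(2)=6$.

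A *counter program* acts on finitely many nonnegative integer counters. It has three kinds of instructions:

- increment a counter and jump;
- jump to one instruction if a counter is zero, and otherwise decrement it and jump to another;
- halt.

**Fact 2.3** (Minsky [10]).

1. *A two-symbol Turing machine with $m$ states, started on a blank tape, can be translated in polynomial time into a counter program with $O(m)$ instructions that starts from zero counters. The program has one halt instruction for each halting state, and reaches it if and only if the machine reaches that state. Each machine step costs between $1$ and $O(2^p)$ instructions, where $p$ is the number of cells visited so far.*
2. *Counter programs compute all partial computable functions. In particular, for some counter program it is undecidable whether it halts when its first counter starts at a given value $w$ and the others start at zero.*

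In the translation, two counters hold the two halves of the tape in binary, and a third is used for doubling and halving.

## 3 Main Result

Section 3.1 builds the payoff matrix. Section 3.2 derives the theorem below from a description of fictitious play in that matrix (Lemma 3.9), and Section 3.3 proves the description.

**Theorem 3.1.** *There is an absolute constant $\kappa$ such that the following holds for all integers $m\ge2$, $n\ge\kappa m$ and $L\ge15$. There are a symmetric $n\times n$ matrix $A$ with entries in $\{-13,\dots,L\}$, an action $h$, a set $S$ of more than $n-\kappa m$ actions, and an integer $\tau\ge\mathrm{BB}(m)$, such that $(h,h)$ is the only pure NE. From every initial profile in $S\times S$, fictitious play is tie-free and satisfies:*

1. *Neither player plays $h$ in rounds $1,\dots,\tau$, and both play $h$ in every later round.*
2. *At the profile played in any round $t\le\tau$, each player's gain is at least $10$.*
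3. *At the empirical profile of round $2\tau$, each player's gain exceeds $(L-1)/4$.*

To normalize payoffs to $[0,1]$, add $13$ and divide by $L+13$. For $L=15$, the bounds in items 2 and 3 become $\frac{10}{28}>\frac13$ and $\frac18$. For $m=\lfloor n/(200\kappa)\rfloor$, a uniformly random profile lies in $S\times S$ with probability at least $0.99$. This gives Theorem 1.1. As $L\to\infty$, the normalized bound in item 3 tends to $\frac14$ per player, which gives the following.

**Corollary 3.2** (No computable rate). *For every $\gamma<\frac12$ there is a finite set $F\subset[0,1]$ of rationals with the following property. No computable function $T$ guarantees $\mathrm{Gap}^{(t)}\le\gamma$ for all $t\ge T(n)$ along all tie-free fictitious play sequences of all $n\times n$ identical payoff games with payoffs in $F$.*

There are finitely many such games for each $n$. So a computable bound in terms of the whole matrix is impossible too.

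### 3.1 Construction and Analysis of the Payoff Matrix $A$

We first introduce a model of computation that suits symmetric matrices.

**Definition 3.3** (Shuttle). A *shuttle* is a triple of integers $(c,a,\varphi)$, called its position, height and flag. It supports four operations:

- $\mathsf{up}$ increases $c$ by one;
- $\mathsf{down}$ decreases $c$ by one;
- $\mathsf{top}$ increases both $a$ and $\varphi$ by one;
- $\mathsf{bot}$ decreases $\varphi$ by one.

The shuttle is *at rest* if $c=\varphi=0$.

Index rows and columns by $(\mathsf{up},\mathsf{down},\mathsf{top},\mathsf{bot})$, and define the symmetric matrix
$$G=\begin{pmatrix}0&0&1&-1\\0&0&-1&1\\1&-1&-1&0\\-1&1&0&0\end{pmatrix}.$$

**Observation 3.4.** Suppose a shuttle starts at $(0,w,0)$, and $N\in\mathbb Z^4$ counts the operations applied to it. Then $c=N_{\mathsf{up}}-N_{\mathsf{down}}$, $a=w+N_{\mathsf{top}}$ and $\varphi=N_{\mathsf{top}}-N_{\mathsf{bot}}$. Hence
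$$GN=(\varphi,\;-\varphi,\;c-a+w,\;-c)^\top .$$

**Definition 3.5** (Shuttle program). A *shuttle program* has finitely many shuttles, and shuttle $r$ starts at $(0,w_r,0)$ for some integer $w_r\ge0$. It also has a finite directed graph $(V,E)$ with no self-loops and a designated initial vertex. Every vertex is of one of three types.

- A *move vertex* has one outgoing edge, labelled $\mathsf{up}_r$ or $\mathsf{down}_r$ for some $r$.
- A *test vertex* has two outgoing edges. Its *hit edge* is labelled $\mathsf{top}_r$ or $\mathsf{bot}_r$ for some $r$, and the other edge is labelled $\mathsf{miss}$.
- A *halting vertex* has no outgoing edge. There is at least one, though it need not be reachable.

The *walk* of the program begins at the initial vertex and performs the operation on each edge that it traverses. A $\mathsf{miss}$ edge performs no operation. At a $\mathsf{top}_r$ test the walk takes the hit edge if and only if $c_r=a_r$. At a $\mathsf{bot}_r$ test it takes the hit edge if and only if $c_r=0$. The program is *legal* if $0\le c_r\le a_r$ and $\varphi_r\in\{0,1\}$ hold for all $r$ throughout the walk.

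We use three gadgets. Each occurrence of a gadget is a fresh copy.

- $\mathrm{Return}(r)$ is a $\mathsf{bot}_r$ test. Its miss edge leads to a $\mathsf{down}_r$ move that returns to the test, and its hit edge is the exit. The gadget has 3 edges and takes $(c,a,1)$ to $(0,a,0)$.
- $\mathrm{Trip}(r)$ is a $\mathsf{top}_r$ test. Its miss edge leads to an $\mathsf{up}_r$ move that returns to the test, and its hit edge enters $\mathrm{Return}(r)$. The gadget has 6 edges and takes $(c,a,0)$ to $(0,a+1,0)$.
- $\mathrm{Nest}(r,r')$ is $\mathrm{Trip}(r)$ with $\mathrm{Trip}(r')$ inserted after the $\mathsf{up}_r$ edge. If both shuttles are at rest and $r$ has height $a$, it performs one trip of $r$ and $a$ trips of $r'$.

When entered in the stated states with $0\le c\le a$, all three gadgets preserve legality. A trip that starts at rest at height $a$ traverses each of its two hit edges once. It traverses each of its other four edges, which we call its *loop edges*, exactly $a$ times.

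**Lemma 3.6** (Shuttles simulate counters). *A counter program with $\ell$ instructions, started from zero counters, can be translated into a legal shuttle program with at most $24\ell$ edges and all $w_r=0$. Halt instructions correspond to halting vertices. The $k$-th instruction executed, unless it is a halt, is simulated by between $1$ and $O(k)$ steps of the walk.*

*Proof.* Represent each counter by two shuttles $r$ and $r'$. Between instructions both are at rest, and the counter equals $a_r-a_{r'}\ge0$. An increment is $\mathrm{Trip}(r)$. A conditional decrement is the following gadget, in which $a\ge a'$ denote the heights of $r$ and $r'$ on entry.

1. Test $\mathsf{top}_{r'}$. On a miss, perform $\mathsf{up}_{r'}$ and $\mathsf{up}_r$ and repeat the test. This is legal because $c_r=c_{r'}<a'\le a$ at every miss. On a hit, continue to step 2.
2. Perform $\mathrm{Return}(r')$. Now $r'$ is at $(0,a'+1,0)$ and $r$ is at $(a',a,0)$.
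3. Test $\mathsf{top}_r$. This is a hit exactly when $a=a'$, that is, when the counter was zero.
4. After a hit, perform $\mathrm{Return}(r)$ and take the zero branch. Both heights are now $a+1$.
5. After a miss, perform $\mathrm{Trip}(r)$ and $\mathrm{Trip}(r')$ and take the other branch. The heights are now $a+1$ and $a'+2$, so the counter has dropped by one.

The gadget has $4+3+2+3+12=24$ edges and leaves both shuttles at rest. Join the gadgets according to the jumps of the program. Each exit edge runs from a $\mathsf{bot}$ test to a $\mathsf{top}$ test or a halting vertex, so no self-loop arises. An instruction raises each height by at most 2, and its duration is linear in the heights involved. ∎

We now turn a shuttle program into a game. Add a new vertex $o\notin V$ and an unlabelled *start edge* $s$ from $o$ to the initial vertex. For an edge $f\in E\cup\{s\}$, let
$$\partial f=e_{\mathrm{head}(f)}-e_{\mathrm{tail}(f)}\in\mathbb Z^{V\cup\{o\}} .$$
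If the labels of $f$ and $g$ are operations on the same shuttle, let $W(f,g)$ be the corresponding entry of $G$. Otherwise let $W(f,g)=0$. Finally, let $\beta(f)=1$ for $\mathsf{miss}$ edges, $\beta(f)=2w_r$ for $\mathsf{top}_r$ edges, and $\beta(f)=0$ for all other edges.

**Definition 3.7** (The matrix $A$). Fix an integer $L\ge15$. The actions are the edges in $E\cup\{s\}$, an action $z_v$ for each $v\in V$, and an action $h_u$ for each halting vertex $u$. For edges $f$ and $g$, set
$$A_{fg}=-5\langle\partial f,\partial g\rangle+2W(f,g)-\beta(f)\,\mathbb 1\{g=s\}-\beta(g)\,\mathbb 1\{f=s\}.\tag{1}$$
The remaining entries of the symmetric matrix $A$ are
$$A_{z_vf}=-13\,[\partial f]_v,\qquad A_{h_uf}=5\,[\partial f]_u,$$
$$A_{z_vz_{v'}}=0,\qquad A_{h_uz_v}=14,\qquad A_{h_uh_{u'}}=L\,\mathbb 1\{u=u'\}.$$

The first term of (1) steers the walk and the second implements the shuttles. The actions $z_v$ are never played. Their purpose is to remove unwanted pure equilibria.

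**Lemma 3.8** (Structural properties of $A$). *For all edges $f,g$ and halting vertices $u$, we have*
$$A_{fg}\le12,\qquad A_{ff}\in\{-10,-12\},\qquad A_{h_uf}\in\{0,5\}.$$
*If all $w_r=0$, then every entry of $A$ lies in $\{-13,\dots,L\}$. The pure NE are exactly the profiles $(h_u,h_u)$, and they are strict.*

*Proof.* The bounds follow from $|\langle\partial f,\partial g\rangle|\le2$, $\langle\partial f,\partial f\rangle=2$, $|W|\le1$, $W(s,\cdot)=0$, and the fact that no edge leaves a halting vertex.

The unique best response to $h_u$ is $h_u$, since $L>14$. Hence $(h_u,h_u)$ is a strict NE, and no other pure NE involves $h_u$. The best responses to $z_v$ are the actions $h_u$, since $14>13$, so no pure NE involves $z_v$. Against an edge $f\in E$, the action $z_{\mathrm{tail}(f)}$ earns $13$ while every edge earns at most $12$. This leaves only $(s,s)$, which pays $-10<A_{h_us}$. ∎

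### 3.2 Lower Bound for Fictitious Play in a Game with Matrix $A$

Fix a legal shuttle program and its matrix $A$. Let $f_1=s$, and let $f_2,f_3,\dots$ be the edges of the walk. Let $\tau\in\mathbb N\cup\{\infty\}$ be the length of the sequence $f_1,f_2,\dots$

**Lemma 3.9** (Fictitious play runs the program). *Fictitious play from $(s,s)$ is tie-free and has the following properties.*

1. *In each round $t\le\tau$, both players play $f_t$. The largest coordinate of $R^{(t)}=C^{(t)}$ lies in $[3,7]$ and exceeds every other coordinate by at least $1$.*
2. *If the walk ends at $u$, both players play $h_u$ in every round after $\tau$. For $k\ge0$, the $h_u$ coordinate of $R^{(\tau+k)}$ equals $5+kL$ and exceeds every other coordinate by at least $3+k$.*

We first deduce the behavior of the Nash gap.

**Lemma 3.10** (The gap falls and returns). *For $t\le\tau$ we have $\mathrm{Gap}^{(t)}\le34/t$. If $\tau<\infty$, each player's gain at the empirical profile of round $2\tau$ is at least $L/4-1/\tau$.*

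*Proof.* Let $M_t=\max_iR_i^{(t)}$ and $Q_t=(X^{(t)})^\top AX^{(t)}$. Since $X^{(t)}=Y^{(t)}$, each player's gain is $M_t/t-Q_t/t^2$. We have $Q_1=-10$. For $t<\tau$, Lemmas 3.8 and 3.9 give
$$Q_{t+1}-Q_t=2M_t+A_{f_{t+1}f_{t+1}}\in[-6,4].$$
Thus $-10t\le Q_t\le4t$ for $t\le\tau$, and each gain is at most $17/t$.

If the walk ends at $u$, then $X^{(2\tau)}=X^{(\tau)}+\tau e_{h_u}$. Therefore
$$M_{2\tau}=5+\tau L,\qquad Q_{2\tau}=Q_\tau+10\tau+\tau^2L\le14\tau+\tau^2L .$$
Each gain is then at least
$$\frac{5+\tau L}{2\tau}-\frac{14\tau+\tau^2L}{4\tau^2}=\frac L4-\frac1\tau .\qquad∎$$

*Proof of Theorem 3.1.* Take an $m$-state machine that halts after $\mathrm{BB}(m)$ steps. Apply Fact 2.3 and Lemma 3.6 to obtain a legal shuttle program with $O(m)$ edges and one halting vertex $u$. Its walk is finite, and $\tau\ge\mathrm{BB}(m)\ge6$. Since $|V|\le|E|+1$, the matrix of Definition 3.7 has at most $\kappa m$ actions for an absolute constant $\kappa$. Put $h=h_u$.

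Duplicate the action $s$ until there are $n$ actions, and let $S$ consist of $s$ and its duplicates. The action $s$ is never a best response along the sequence of Lemma 3.9, so the duplicates create no ties. They create no pure NE either. Every initial profile in $S\times S$ gives the same cumulative utilities and the same gains as $(s,s)$.

Item 1 now follows from Lemma 3.9. For item 2, the profile $(f_t,f_t)$ pays at most $-10$, while deviating to $h$ pays at least $0$. Item 3 follows from Lemma 3.10, because $1/\tau<1/4$. ∎

### 3.3 Strategy Switches and Proof of Lemma 3.9

Suppose that both players have played $f_1,\dots,f_t$ and that $f_t$ ends at $v\in V$. As $A$ is symmetric, $R^{(t)}=C^{(t)}$. We compute this vector exactly. The incidence vectors telescope:
$$\sum_{k\le t}\partial f_k=e_v-e_o .\tag{2}$$

**Proposition 3.11** (Cumulative utilities). *For $f\in E$,*
$$R^{(t)}_f=5\,\mathbb 1\{f\text{ leaves }v\}-5\,\mathbb 1\{f\text{ enters }v\}+\sigma(f),$$
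*where $\sigma(f)$ depends on the label of $f$ and the current state of the shuttles:*

| label of $f$ | $\mathsf{up}_r$ | $\mathsf{down}_r$ | $\mathsf{top}_r$ | $\mathsf{bot}_r$ | $\mathsf{miss}$ |
|---|---|---|---|---|---|
| $\sigma(f)$ | $2\varphi_r$ | $-2\varphi_r$ | $-2(a_r-c_r)$ | $-2c_r$ | $-1$ |

*Moreover,*
$$R_s^{(t)}\le-5,\qquad R^{(t)}_{z_{v'}}=-13\,\mathbb 1\{v'=v\},\qquad R^{(t)}_{h_u}=5\,\mathbb 1\{u=v\}.$$

*Proof.* Sum (1) over $g=f_1,\dots,f_t$. An edge $f\in E$ does not touch $o$, so by (2) the first term contributes $-5[\partial f]_v$. Observation 3.4 evaluates the second term. The start edge was played exactly once, so the third term contributes $-\beta(f)$, and the fourth vanishes. For a $\mathsf{top}_r$ edge, the second and third terms add up to $2(c_r-a_r+w_r)-2w_r$. The other entries of the table are immediate.

For $f=s$, the first term contributes $-5[\partial s]_v-5\le-5$ and the rest is nonpositive. The last two formulas follow directly from (2). ∎

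*Proof of Lemma 3.9.* We use induction on $t$. Legality gives $\sigma(f)\le2$ for every $f\in E$. So every action has cumulative utility at most $2$, with the possible exceptions of the edges leaving $v$ and, if $v$ is halting, of $h_v$. There are three cases.

- If $v$ is a move vertex, its outgoing edge has utility $5$ or $5\pm2$, which lies in $[3,7]$.
- If $v$ is a test vertex, its miss edge has utility $4$. Its hit edge has utility $5$ when the shuttle is at the tested wall, and at most $3$ otherwise.
- If $v$ is a halting vertex, then $h_v$ has utility $5$.

In the first two cases $f_{t+1}$ is the unique best response of both players, with a lead of at least $1$. In the third case $h_v$ is the unique best response, with a lead of at least $3$. This proves item 1, and item 2 for $k=0$.

Each play of $h_v$ adds $L\ge15$ to the utility of $h_v$ and at most $14$ to that of any other action. The lead therefore grows by at least $1$ per round, which proves item 2. ∎

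## 4 Further Results

The size of the game does not have to grow with the computation.

**Theorem 4.1** (Undecidable equilibrium selection). *There are symmetric integer matrices $A(0),A(1),\dots$ of one fixed size, which differ only in one off-diagonal entry and its mirror image, with the following properties. Each game has the same unique pure NE $(h,h)$, and fictitious play from a fixed profile $(s,s)$ is tie-free. It either plays $(h,h)$ from some round on or never plays $h$. Given $w$, it is undecidable which of the two occurs in $A(w)$.*

*Proof.* Take the counter program of Fact 2.3(2), with its halt instructions merged into one, and translate it as in Lemma 3.6. Let $r$ be the shuttle whose trip increments the first counter. Add a shuttle $r_0$ with initial height $w$, and begin the program with $\mathrm{Nest}(r_0,r)$. This loads $w$ into the first counter.

Exactly one edge $f$ is labelled $\mathsf{top}_{r_0}$, so $w$ enters the matrix only through $A_{sf}=A_{fs}=5-2w$. By Lemmas 3.8 and 3.9, play settles at the unique pure NE if the program halts on $w$. Otherwise $h$ is never played. ∎

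In a single game, the limit itself can be non-computable. A real number is *limit computable* if it is the limit of a computable sequence of rationals. Every limiting frequency of a tie-free sequence in an integer game is of this kind. Specker [16] showed that some such numbers in $[0,1]$ are not *computable*, meaning that no algorithm approximates them to a prescribed accuracy.

**Theorem 4.2** (Non-computable limits). *Let $\lambda\in[0,1]$ be limit computable. There is an integer identical payoff game with a tie-free fictitious play sequence that converges to a NE $(x^\star,x^\star)$, where $x^\star$ gives total probability $\lambda$ to four designated actions.*

*If $\lambda$ is not computable, then for every computable sequence of positive rationals $\rho(t)\to0$,*
$$\|\hat x^{(t)}-x^\star\|_1>\rho(t)\quad\text{for infinitely many }t .$$

The proof is in Appendix A.

The last two results mark the limits of our lower bound. Item 1 below shows that the constant $\frac12$ in Corollary 3.2 is optimal. Item 2 is a quantitative form of the potential argument of [11]. It gives $\min_{t\le T}\mathrm{Gap}^{(t)}=O(1/\log T)$, as claimed in Remark 1.2.

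**Proposition 4.3.** *Every fictitious play sequence of an identical payoff game with payoffs in $[0,1]$ satisfies:*

1. *$\mathrm{Gap}^{(t)}\le\frac12+\frac2t$ for all $t\ge1$;*
2. *$\sum_{t\ge1}\frac{t}{(t+1)(t+2)}\,\mathrm{Gap}^{(t)}\le1$.*

**Theorem 4.4** (Nondegenerate games). *Consider nondegenerate identical payoff games with integer payoffs, with ties broken toward the smallest index.*

1. *Fictitious play is eventually periodic. Given the matrix and the initial profile, one can compute its limit and a constant $K$ such that the empirical profile of round $t$ is within $\ell_1$-distance $K/t$ of the limit.*
2. *Deciding whether fictitious play converges to a given strict NE is PSPACE-hard, even for tie-free sequences.*

The proofs are in Appendices B and C.

## 5 A Worked Example

The following small instance can be checked by hand. Take a single $\mathrm{Trip}$ with initial height $0$, and direct its exit edge back to its entrance. Write $\mathsf m_1$ and $\mathsf m_2$ for the miss edges of the two tests. In the order $(s,\mathsf m_1,\mathsf{up},\mathsf{top},\mathsf m_2,\mathsf{down},\mathsf{bot})$, formula (1) gives
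$$\begin{pmatrix}
-10&4&-5&5&-1&0&-5\\
4&-10&10&-5&0&0&5\\
-5&10&-10&7&0&0&-7\\
5&-5&7&-12&5&-7&10\\
-1&0&0&5&-10&10&-5\\
0&0&0&-7&10&-10&7\\
-5&5&-7&10&-5&7&-10
\end{pmatrix}.$$
We omit the actions $z_v$ and $h_u$, which are never played here. The first nine rounds are as follows, with the next best response in bold.

| $t$ | action played | $R^{(t)}$ | $(c,a,\varphi)$ |
|---|---|---|---|
| 1 | $s$ | $(-10,4,-5,\mathbf 5,-1,0,-5)$ | $(0,0,0)$ |
| 2 | $\mathsf{top}$ | $(-5,-1,2,-7,4,-7,\mathbf 5)$ | $(0,1,1)$ |
| 3 | $\mathsf{bot}$ | $(-10,\mathbf 4,-5,3,-1,0,-5)$ | $(0,1,0)$ |
| 4 | $\mathsf m_1$ | $(-6,-6,\mathbf 5,-2,-1,0,0)$ | $(0,1,0)$ |
| 5 | $\mathsf{up}$ | $(-11,4,-5,\mathbf 5,-1,0,-7)$ | $(1,1,0)$ |
| 6 | $\mathsf{top}$ | $(-6,-1,2,-7,\mathbf 4,-7,3)$ | $(1,2,1)$ |
| 7 | $\mathsf m_2$ | $(-7,-1,2,-2,-6,\mathbf 3,-2)$ | $(1,2,1)$ |
| 8 | $\mathsf{down}$ | $(-7,-1,2,-9,4,-7,\mathbf 5)$ | $(0,2,1)$ |
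| 9 | $\mathsf{bot}$ | $(-12,\mathbf 4,-5,1,-1,0,-5)$ | $(0,2,0)$ |

After $s$, the play consists of the blocks $(\mathsf m_1\,\mathsf{up})^a\,\mathsf{top}\,(\mathsf m_2\,\mathsf{down})^a\,\mathsf{bot}$ for $a=0,1,2,\dots$ The largest cumulative utility stays bounded. The unbounded register is stored in the deficit of the $\mathsf{top}$ action, which is $5-2a$ at the start of block $a$.

## 6 Conclusion

The Monderer–Shapley theorem has no effective version. In two-player identical payoff games, fictitious play can carry out an arbitrary computation while its Nash gap decays, and the outcome of that computation decides whether the gap returns to a constant. This separates potential games from zero-sum games, where Robinson's argument gives an explicit rate.

Two questions remain open. We do not know whether uncomputability persists for payoffs in $\{0,1\}$. For nondegenerate games, Theorem 4.4 gives a computable bound on the convergence time, but it does not determine how fast that bound must grow.

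## A Proof of Theorem 4.2

**A counter program.** Allow two extra instructions, $\mathrm{emit}_0$ and $\mathrm{emit}_1$, which leave the counters unchanged. We build a program whose text contains each of them once and which runs in stages $j=1,2,\dots$ Stage $j$ executes $O(j^2)$ ordinary instructions. It also executes $\mathrm{emit}_1$ exactly $p_j$ times and $\mathrm{emit}_0$ exactly $j-p_j$ times, where $p_j/j\to\lambda$.

By Fact 2.3(2), some counter program lists rationals in $[0,1]$ that converge to $\lambda$. It does so by passing a designated instruction with the numerator and denominator in two counters. In stage $j$, run this program from zero counters for $j$ instructions, using another counter as a clock. Keep a copy of the last fraction $u/v$ listed, or of $0/1$ if none was listed. Since $u,v\le j$, we can do the copying, compute $p_j=\lfloor ju/v\rfloor$ and clear the work counters with $O(j^2)$ instructions. Two loops then perform the emissions. As $j\to\infty$ we have $u/v\to\lambda$, and hence $p_j/j\to\lambda$.

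**The shuttle program.** Translate the ordinary instructions as in Lemma 3.6. Add two new shuttles $r,r'$ of initial height $0$, and implement each of the two emit instructions by its own copy of $\mathrm{Nest}(r,r')$. Add an isolated halting vertex. The resulting program is legal and never halts. For $b\in\{0,1\}$, let $E_b$ be the set of four loop edges of $\mathrm{Trip}(r')$ inside the gadget for $\mathrm{emit}_b$.

The $N$-th emission performs $N-1$ trips of $r'$, at heights $N^2/2+O(N)$. If it is an $\mathrm{emit}_b$, it therefore traverses each edge of $E_b$ exactly $N^3/2+O(N^2)$ times and takes $O(N)$ other steps. In stage $j$ we have $N=j^2/2+O(j)$. So during that stage:

- each edge of $E_1$ is traversed $p_j\,j^6/16+O(j^6)$ times;
- each edge of $E_0$ is traversed $(j-p_j)\,j^6/16+O(j^6)$ times;
- the emissions take $O(j^3)$ other steps;
- the ordinary instructions take $O(j^5)$ steps, because there are $O(j^2)$ of them and their shuttles have height $O(j^3)$.

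Stage $j$ thus lasts $j^7/4+O(j^6)$ steps. The share of each edge of $E_1$ in the stage tends to $\lambda/4$, and the share of each edge of $E_0$ tends to $(1-\lambda)/4$. The length of the stage is negligible compared with the $\Theta(j^8)$ steps that precede it. By Lemma 3.9, $\hat x^{(t)}=\hat y^{(t)}$ converges to the distribution $x^\star$ with these weights. By Lemma 3.10 and continuity, $(x^\star,x^\star)$ is a NE.

**The rate.** Suppose that $\|\hat x^{(t)}-x^\star\|_1\le\rho(t)$ for all $t\ge t_0$. Given a rational $\delta>0$, find $t\ge t_0$ with $\rho(t)\le\delta$ and simulate $t$ rounds. The empirical weight of $E_1$ is then within $\delta$ of $\lambda$. Hence $\lambda$ is computable. ∎

## B Proof of Proposition 4.3

Let $M_t=\max_iR_i^{(t)}$, $M_t'=\max_jC_j^{(t)}$ and $Q_t=(X^{(t)})^\top AY^{(t)}$, all equal to zero at $t=0$. Then
$$\mathrm{Gap}^{(t)}=\frac{M_t+M_t'}{t}-\frac{2Q_t}{t^2},\qquad Q_{t+1}=Q_t+M_t+M'_t+A_{i^{(t+1)}j^{(t+1)}}\ge Q_t+M_t+M'_t .$$

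**Item 1.** Since payoffs lie in $[0,1]$, we have $M_t\le t$ and $M_{t-k}\ge\max\{M_t-k,0\}$ for $1\le k\le t$. Therefore
$$\sum_{k=0}^{t-1}M_k\ge\sum_{k\ge1}\max\{M_t-k,0\}\ge\frac{M_t(M_t-1)}2 ,$$
and the same holds for $M'$. With $\mu=M_t/t$ and $\mu'=M'_t/t$, this gives
$$\mathrm{Gap}^{(t)}\le(\mu-\mu^2)+(\mu'-\mu'^2)+\frac{\mu+\mu'}t\le\frac12+\frac2t .$$

**Item 2.** The two relations at the start of the proof give $Q_{t+1}\ge\frac{t+2}tQ_t+t\,\mathrm{Gap}^{(t)}$. Equivalently,
$$\frac{Q_{t+1}}{(t+1)(t+2)}-\frac{Q_t}{t(t+1)}\ge\frac{t\,\mathrm{Gap}^{(t)}}{(t+1)(t+2)} .$$
Sum over $t$ and use $0\le Q_t\le t^2$. ∎

## C Proof of Theorem 4.4

### C.1 Periodicity and computability

**The limit.** A nondegenerate game has finitely many equilibria [17]. The empirical profile moves by $O(1/t)$ per round, so by Theorem 2.2 it converges to a single equilibrium $(x^\star,y^\star)$. Let $I$ and $J$ be the two supports. Nondegeneracy implies that $|I|=|J|$, and that $I$ and $J$ are exactly the sets of best responses to $y^\star$ and $x^\star$. So from some round $t_0$ on, all best responses lie in $I$ and $J$.

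Subtract $(x^\star)^\top Ay^\star$ from every payoff, and let $D$ be the $I\times J$ block of the resulting matrix. Viewing $x^\star$ and $y^\star$ as vectors indexed by $I$ and $J$, we have $Dy^\star=0$ and $D^\top x^\star=0$.

The kernel of $D$ is spanned by $y^\star$. Otherwise it would contain a nonzero vector whose coordinates sum to zero. Move from $y^\star$ along that vector until a coordinate vanishes or a row outside $I$ becomes a best response. Either event contradicts nondegeneracy. It follows that $D$ has rank $|I|-1$, that its range is $(x^\star)^\perp$, and that the range of $D^\top$ is $(y^\star)^\perp$.

**The utility differences are bounded.** For $t\ge t_0$, the number $\langle x^\star,R_I^{(t)}\rangle$ is constant, because $D^\top x^\star=0$. Subtract it from every coordinate of $R_I^{(t)}$ to obtain $r_t\in(x^\star)^\perp$. Define $r'_t\in(y^\star)^\perp$ from $C_J^{(t)}$ in the same way. Put $N_t=\|r_t\|+\|r_t'\|$. Convergence of the empirical profile gives $N_t=o(t)$.

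Choose vectors with $D\eta_{t_0}=r_{t_0}$ and $D^\top\xi_{t_0}=r'_{t_0}$, and set
$$\xi_{t+1}=\xi_t+e_{i^{(t+1)}},\qquad\eta_{t+1}=\eta_t+e_{j^{(t+1)}} .$$
Then $D\eta_t=r_t$ and $D^\top\xi_t=r_t'$ for all $t\ge t_0$. Let
$$P_t=\xi_t^\top D\eta_t=(r_t')^\top D^+r_t ,$$
where $D^+$ is the pseudoinverse. There are constants $K_0,\theta>0$ such that
$$|P_t|\le K_0N_t^2,\qquad P_{t+1}-P_t=\max r_t+\max r'_t+D_{i^{(t+1)}j^{(t+1)}}\ge\theta N_t-K_0 .\tag{3}$$
The last inequality holds because $r_t$ and $r_t'$ are orthogonal to strictly positive vectors.

By (3), there are $K_1,\theta'>0$ such that
$$|P_t|\ge K_1\quad\Longrightarrow\quad P_{t+1}-P_t\ge\theta'\sqrt{|P_t|}.$$
If $P_t\ge K_1$ ever held, then $P_t$ would grow at least quadratically from that round on. This would contradict $P_t\le K_0N_t^2=o(t^2)$. So $P_t$ is bounded above. It is also bounded below, since it never drops by more than $K_0$ in one round and it increases whenever $P_t\le-K_1$. Its increments are therefore bounded, and (3) shows that $N_t$ is bounded.

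The differences between coordinates of $R_I^{(t)}$, and between coordinates of $C_J^{(t)}$, are thus bounded integers. They determine the next profile and their own next values. Hence the play is eventually periodic.

**Detecting the period.** Simulate the play and search for $t_1,p\ge1$ such that the empirical profile of the block of rounds $t_1+1,\dots,t_1+p$ is a NE. Such a block exists, because the average over an eventual period is the limit $(x^\star,y^\star)$.

Any such block repeats forever. Indeed, the vector $\Lambda=R^{(t_1+p)}-R^{(t_1)}$ is maximal at every row used in the block. If one of these rows is the first maximizer of a vector $R$, it is also the first maximizer of $R+\Lambda$. The same is true for columns. By induction on $t>t_1$, round $t+p$ repeats round $t$.

The search therefore terminates and outputs the limit. Each empirical strategy of round $t$ is within $\ell_1$-distance $2(t_1+p)/t$ of its limit. This proves item 1.

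### C.2 Hardness

Fix a language in PSPACE and an input. Build a Turing machine with polynomially many states that writes the input and decides it, ending in one of two halting states. Apply Fact 2.3, Lemma 3.6 and Definition 3.7 with $L=15$. In polynomial time we obtain an $n\times n$ matrix $A$ and a polynomially bounded integer $q$ with $\tau\le2^q$. Fictitious play converges to $(h_{\mathrm{acc}},h_{\mathrm{acc}})$ if the input is accepted, and to $(h_{\mathrm{rej}},h_{\mathrm{rej}})$ otherwise.

**Stability.** Let $A'$ be any matrix whose entries differ from those of $A$ by less than $2^{-q-1}$. Along the sequence of Lemma 3.9, the difference between two cumulative utilities after $t$ rounds changes by less than $t/\tau$. This is at most $1$ for $t\le\tau$ and at most $1+k$ for $t=\tau+k$. By the leads in Lemma 3.9, fictitious play in $A'$ is tie-free and produces the same sequence. Both equilibria remain strict.

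**Removing degeneracy.** Take $A'=A+\delta B$ with $B_{ij}=(i+1)^j$. If $A'$ is degenerate, then for some $k$ there is a $(k+1)\times k$ submatrix of $A'$ or $A'^\top$ that becomes singular when the column $\mathbf 1$ is appended.

Each such determinant is a polynomial in $\delta$ with integer coefficients of absolute value at most $H=2^{\mathrm{poly}(n)}$. Its coefficient of $\delta^k$ is a generalized Vandermonde determinant with distinct positive nodes and distinct exponents, so it is nonzero. By Cauchy's bound, the polynomial has no root in $(0,\frac1{1+H})$.

Choose $\delta$ to be a power of $\frac12$, of polynomial bit length, with
$$\delta<\frac1{1+H}\qquad\text{and}\qquad\delta\,(n+1)^n<2^{-q-1}.$$
Then $A'/\delta$ is a nondegenerate integer matrix. Fictitious play in it converges to $(h_{\mathrm{acc}},h_{\mathrm{acc}})$ if and only if the input is accepted. This proves item 2. ∎
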